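# Maximal curves of genus greater than $q^{5/3}$ are quotients of the Hermitian curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every $\mathbb F_{q^2}$-maximal curve of genus $g>q^{5/3}$ is a Galois quotient of the Hermitian curve. The Giulietti–Korchmáros curves show that the exponent is optimal and that the threshold is optimal up to an asymptotic factor $2$. It follows that the maximal curve of third largest genus is unique for every $q\ge 223$, and that the limits of $g/q^2$ are exactly $0$ and the numbers $1/(2m)$.

## 1. Introduction

A smooth, projective, geometrically irreducible curve of genus $g$ over $\mathbb F_{q^2}$ is *maximal* if it has $q^2+1+2gq$ rational points. The basic examples are the Hermitian curve
$$\mathcal H_q:\ x_0^{q+1}+x_1^{q+1}+x_2^{q+1}=0$$
and its quotients by subgroups of $\operatorname{Aut}(\mathcal H_q)=\mathrm{PGU}(3,q)$. These are not the only examples. For $q>8$ a cube, Giulietti and Korchmáros [GK] constructed a maximal curve of genus
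$$\tfrac12\,(q^{5/3}-2q+q^{2/3})$$
that is not covered by $\mathcal H_q$. How large the genus of such a curve can be is an open problem; see for instance [GS].

### Previous results

Put
$$g_1=\frac{q(q-1)}2,\qquad g_2=\Big\lfloor\frac{(q-1)^2}4\Big\rfloor,\qquad g_3=\Big\lfloor\frac{q^2-q+4}6\Big\rfloor,\qquad \lambda_q=\Big\lfloor\frac{q^2-2q+5}8\Big\rfloor .$$

* A maximal curve with $g>g_3$ has genus $g_1$ or $g_2$ [Ih, FT, KT2]. It is $\mathcal H_q$ [RS] or the quotient of $\mathcal H_q$ by an involution ([FGT], [AT], [KT2], [HKT, Ch. 10]).
* Uniqueness in genus $g_3$ is a well-known open problem. Beelen, Montanucci and Niemann [BMN] recently settled it in characteristic $3$. In other characteristics they report it as known for $q\le 11$.
* Tafazolian [T] recently proved the Korchmáros–Torres conjecture and classified the maximal curves whose genus exceeds the Halphen number of their Frobenius dimension. For $3\nmid q$, his results confine the genera above $\lambda_q$ to at most three values and an interval of $q/6+O(1)$ integers.

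Thus the best known genus threshold forcing a maximal curve to be covered by $\mathcal H_q$ was about $q^2/6$.

### New results

**Theorem.** *Let $q$ be any prime power and let $X$ be an $\mathbb F_{q^2}$-maximal curve of genus $g>q^{5/3}$. Then $X$ is $\mathbb F_{q^2}$-isomorphic to $\mathcal H_q/G$ for some subgroup $G\le \mathrm{PGU}(3,q)$.*

By [GK], the bound $q^{5/3}$ cannot be replaced by $cq^{5/3}$ with $c<1/2$. We do not determine the best constant in $[1/2,1]$.

**Corollary 1.** *If a maximal curve has genus $g>q^{5/3}$, then $q^2/m-q\le 2g\le q^2/m$ for some integer $m\geq 1$. The limits of $g/q^2$ along sequences of maximal curves with $q\to\infty$ are exactly $0$ and the numbers $1/(2m)$, $m\ge1$.*

**Corollary 2.** *For $q\ge223$ there is exactly one maximal curve of genus $g_3$, up to $\mathbb F_{q^2}$-isomorphism. For $q\ge 521$, the genera greater than $\lambda_q$ of maximal curves are $g_1$, $g_2$ and those in the following table. Each is attained by exactly one curve.*

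| $q \bmod 3$ | genera |
|---|---|
| $0$ | $q(q-1)/6,\quad q(q-3)/6$ |
| $1$ | $q(q-1)/6$ |
| $2$ | $(q^2-q+4)/6,\quad (q^2-q-2)/6,\quad (q-1)(q-2)/6$ |

### Method

We start from the idea of Fuhrmann, Garcia and Torres [FGT], who combine the equivalence $qP+\mathrm{Fr}(P)\sim(q+1)P_0$ with Castelnuovo theory. Castelnuovo's method places $X$ on a surface $S$ of degree $d$ with $6d^3<q$ (§3). The equivalence and a height estimate then force a two-parameter family of hyperplane sections of $S$ to be rational (§4). On each of these curves, $X$ cuts out a projective copy of $\mathbb P^1(\mathbb F_q)$ (§5). From this we construct a Galois cover $\mathbb P^2\to S$ under which $X$ pulls back to $\mathcal H_q$ (§6).

The guiding picture is the classical fact that a path geometry is flat when both it and its dual are projective (Tresse, Cartan; compare [Hi]). We use no result from that theory.

## 2. Setting

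Let $k=\overline{\mathbb F}_q$, of characteristic $p$, and put $n=q+1$ and $\theta=q^{1/3}$. Let $X$ be maximal of genus $g>\theta^5$. By the first result quoted above, we may assume $g\le g_3$. This forces
$$\theta>6 .$$

For vectors $P,Q$ write $P\cdot Q=\sum P_iQ_i$, and let $Q^\perp$ be the hyperplane $\{P: P\cdot Q=0\}$. Let $\sigma$ raise all coordinates to the $q$-th power. For a polynomial $F$, let $F^\sigma$ be obtained by raising its coefficients to the $q$-th power.

Korchmáros and Torres [KT1, Theorem 3.6] deduced the following from [FGT, Corollary 1.2]: $X$ is $\mathbb F_{q^2}$-isomorphic to a smooth nondegenerate curve of degree $n$ in some $\mathbb P^r$ on which $P\cdot\sigma P=0$. We identify $X$ with this curve. Since $g<g_1$, we have $r\ge3$.

Put $X'=\sigma X$, so that $\sigma X'=X$. For points $P\in X$ and $Q\in X'$ that are not $\mathbb F_{q^2}$-rational, we have the equalities of divisors
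$$X\cap Q^\perp=q[\sigma^{-1}Q]+[\sigma Q],\qquad X'\cap P^\perp=q[\sigma^{-1}P]+[\sigma P]. \tag{1}$$
Indeed, as a function of $P_1\in X$, the expression $P_1\cdot\sigma P=P_1\cdot\sigma(P-P_1)$ vanishes to order at least $q$ at $P$, and it also vanishes at $\sigma^2P$. These equalities hold over any algebraically closed extension of $k$.

We use two standard facts on surfaces.

**Adjunction.** Let $V$ be an integral surface that is a divisor in a smooth threefold. Let $\rho:\tilde V\to V$ be the minimal resolution of its normalization. Then
$$\rho^*K_V\sim K_{\tilde V}+D,\qquad D\ge0\ \text{ supported over }\operatorname{Sing}V. \tag{2}$$
This follows from the effectivity of the conductor and the negativity lemma.

**Hodge inequality.** If $A,B,C$ are nef classes on a smooth projective surface and $A^2>0$, then
$$A^2\,(B\cdot C)\le 2(A\cdot B)(A\cdot C). \tag{3}$$
To see this, project $B$ and $C$ to the negative definite space $A^\perp$ and apply the Cauchy–Schwarz inequality.

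## 3. A surface of small degree

Let $a_m=h^0(\mathcal O_X(m))-h^0(\mathcal O_X(m-1))$. This is the rank of the restriction of $H^0(\mathcal O_X(m))$ to any hyperplane section. The $a_m$ are nondecreasing and at most $n$, and Riemann–Roch gives
$$g=\sum_{m\ge1}(n-a_m). \tag{4}$$

**Lemma 1.** $a_{i+j}\ge\min(n,\ a_i+a_j-1)$.

*Proof.* The generic hyperplane section of $X$ is $\operatorname{Spec}\Lambda'$, where $\Lambda'$ is a separable extension of degree $n$ of the function field $\Lambda$ of the dual projective space. The variety of triples consisting of two distinct points of $X$ and a hyperplane through them is irreducible. So the monodromy group is 2-transitive, and $\Lambda'/\Lambda$ has no proper intermediate field.

Let $V_m\subset\Lambda'$ be the $\Lambda$-span of $x_0^{-m}H^0(\mathcal O_X(m))$. Then $\dim V_m=a_m$ and $V_iV_j\subset V_{i+j}$. The linear Kneser theorem [HLX] states that nonzero subspaces $A,B$ of a finite separable extension satisfy
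$$\dim AB\ge\dim A+\dim B-\dim\{x: xAB\subset AB\},$$
where $AB$ is the span of the products. The last set is an intermediate field. For $A=V_i$ and $B=V_j$, it is therefore either $\Lambda$ or $\Lambda'$, and in the second case $V_iV_j=\Lambda'$. ∎

**Lemma 2.** *Let $X_*$ be a birational image of $X$ under a linear projection whose centre, possibly empty, misses $X$. Suppose $X_*$ lies on an irreducible surface of degree $d\le\theta^2$, and put $\kappa=(d-1)(d-2)$. Then*
$$6d^3<q\qquad\text{and}\qquad 2dg\le(q+\kappa)^2. \tag{5}$$

*Proof.* A general hyperplane cuts the surface in an integral curve of degree $d$ containing $n$ distinct points of $X_*$. If $md\le q$, a form of degree $m$ vanishing at these points vanishes on the curve. Projecting the curve birationally to a plane, we see that for $md\le q$ the number $a_m$ is at least the value at $m$ of the Hilbert function of a plane curve of degree $d$. We will also use the inequality $\sum_{m\ge1}\max(0,N-mb)\le N^2/(2b)$ for $N,b>0$.

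Let $\mu=\lfloor\theta\rfloor$ and $b=(\mu+3)/2$. Suppose $d>\mu$. Since $\mu d\le q$, we get $a_\mu\ge\binom{\mu+2}2=1+\mu b$. Lemma 1 then gives $a_m\ge\min(n,\,1+(m-\mu+1)b)$ for all $m$. We have $(\mu-1)b\le(\theta+1)^2/2\le0.7\,\theta^2$ and $2b>\theta+2$. Hence, by (4),
$$g\le\frac{(q+(\mu-1)b)^2}{2b}\le\frac{\theta^4(\theta+0.7)^2}{\theta+2}<\theta^5,$$
a contradiction. So $d\le\theta$.

Let $m_1=\lfloor q/d\rfloor$. For $m\le m_1$ we have $a_m\ge md+1-\kappa/2$. By Lemma 1,
$$a_m\ge\min(n,\ md+1-\kappa)$$
for $m\le 2m_1$. As $2m_1d+1-\kappa\ge 2q+1+d-d^2\ge n$, this holds for all $m$. Now (4) gives $2dg\le(q+\kappa)^2$.

Finally, put $x=d/\theta\le1$. Since $\kappa\le d^3/8$, the inequality just proved gives $2x<(1+x^3/8)^2$. The convex function $(1+x^3/8)^2-2x$ is negative at $0.55$ and at $1$. So $x<0.55$, and $6x^3<1$. ∎

**Proposition 3.** *The curve $X$ lies on an irreducible surface $S\subset\mathbb P^r$ with $\sigma^2S=S$, whose degree $d\ge 2$ satisfies (5).*

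*Proof.* For $m=\lfloor\sqrt{6q}\rfloor\le\theta^2$ we have $\binom{m+3}3>mn+1\ge h^0(\mathcal O_X(m))$. So a general projection of $X$ to $\mathbb P^3$ lies on an irreducible surface of degree at most $\theta^2$. By Lemma 2, this degree is less than $\theta$.

Choose general coordinates $\xi_0,\dots,\xi_r$, and let $X_j\subset\mathbb P^j$ be the image of $X$ under the first $j+1$ of them. Suppose that $X_j$, with $3\le j<r$, lies on an irreducible surface $S_j$ of degree less than $\theta$. By the first paragraph, some nonzero form $F(\xi_0,\xi_1,\xi_2,\xi_{j+1})$ of degree less than $\theta$ vanishes on $X$.

The form $F$ does not vanish on the cone over $S_j$ in $\mathbb P^{j+1}$. Otherwise its coefficients with respect to $\xi_{j+1}$ would vanish on the plane curve $X_2$, which has degree $n$. So $F$ cuts the cone in surfaces of total degree less than $\theta^2$. One of them contains $X_{j+1}$, and it has degree less than $\theta$ by Lemma 2. Induction produces $S$.

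We have $d\ge2$ because $X$ is nondegenerate. If $\sigma^2S\ne S$, then $X\subset S\cap\sigma^2S$ gives $n\le d^2$, which is false. ∎

Fix $S$ and put $S'=\sigma S$. The map $\sigma$ interchanges $(X,S)$ and $(X',S')$, so each statement below has a symmetric counterpart. Put
$$w=\deg\omega_X(2)=2g+2q.$$
By (5) and $\kappa^2\le dq$,
$$dw-qn\le 2q\kappa+\kappa^2+(2d-1)q\le 2d^2q. \tag{6}$$

## 4. Rational hyperplane sections

For $R\in S$ and $Q\in S'$, define the curves
$$C_R=S'\cap R^\perp,\qquad C_Q=S\cap Q^\perp .$$

Let $\tilde S$ be the minimal resolution of the normalization of $S$, with hyperplane class $H$. Apply (2) to a general projection of $S$ to $\mathbb P^3$. This gives
$$K_{\tilde S}+D\sim(d-4)H,\qquad D\ge0 .$$
The singular curve of the projected surface has degree at most $d(d-1)<n$. Hence $S$ is smooth at the general point of $X$, and the strict transform $\tilde X$ is not a component of $D$. By adjunction,
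$$\tilde X^2\ge 2g-2-(d-4)n>2n. \tag{7}$$

Let $x=\xi_1/\xi_0$ and $y=\xi_2/\xi_0$ be general affine coordinates. The Plücker coordinates of the tangent plane of $S$ are Wronskians of three sections of $H$, so they are sections of $K_{\tilde S}+3H$. Multiply them by the equation of $D$, and contract with $\xi_0\wedge\xi_2$ and with $\xi_0\wedge\xi_1$. Up to sign, we obtain two vectors $e_0,e_1$ with entries in $H^0(\tilde S,(d-1)H)$. At a point $R$ normalized by $\xi_0(R)=1$, they equal $\partial_xR$ and $\partial_yR$ times a common factor. This factor is nonzero at the general point of $X$.

Let $K=k(X)$ and let $P\in X(K)$ be the generic point. Put $\dot P=dP/dx$ and $\tau=dy/dx\in K$. Then $\dot P$ is proportional to $e_0+\tau e_1$.

**Lemma 4.** *Over $\overline K$, the set $S'\cap P^\perp\cap\dot P^\perp$ is finite and contains $\sigma P$.*

*Proof.* By (1), $P\cdot\sigma P=\dot P\cdot\sigma P=0$, whereas $\dot P\cdot\sigma^{-1}P\ne0$. Suppose the set contains an irreducible curve $C$. By (1), $C$ can meet $X'$ only at $\sigma P$. At that point $S'$ is smooth and $P^\perp$ is transversal to $X'$. So $\tilde C\cdot\tilde X'\le1$ on the resolution of $S'$.

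Since $X$ is nondegenerate, $P^\perp$ contains no $k$-point, so $C$ is not defined over $k$. Thus $\tilde C$ is the geometric generic member of a nonconstant family of curves, and it is nef. Now (3) gives $(\tilde X')^2\,(H\cdot\tilde C)\le2n$, contradicting (7). ∎

Let $\mathrm{Ch}(a,b,u)$ be the Chow form of $S'$. It has degree $d$ in each of the vectors $a,b,u$, and the following standard properties.

* Its coefficients with respect to $u$ are forms of degree $d$ in the coordinates of $a\wedge b$.
* $\mathrm{Ch}(a,\cdot,\cdot)$ is the Chow form of the cycle cut on $S'$ by $a^\perp$.
* $\mathrm{Ch}(a,b,\cdot)\neq0$ exactly when $S'\cap a^\perp\cap b^\perp$ is finite. In that case it is proportional to $\prod_{i=1}^d(u\cdot A_i)$, where the $A_i$ are the intersection points counted with multiplicity.

Let $h$ be the projective height over $\overline K$, normalized so that a $K$-point has the degree of the corresponding map from $X$. Thus $h(P)=n$ and $h(\sigma P)=qn$. The height of a nonzero polynomial is the height of its coefficient vector. Heights are nonnegative, and $h(F_1F_2)=h(F_1)+h(F_2)$ by Gauss's lemma.

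**Proposition 5.** *There is an open subset $U$ of the smooth locus of $S$, meeting $X$, such that for every $R\in U$:*

1. *$R,e_0,e_1$ span the tangent plane at $R$;*
2. *$C_R$ is irreducible and generically reduced;*
3. *the function $s=-(e_0\cdot Q)/(e_1\cdot Q)$ of $Q\in C_R$ is a birational map to $\mathbb P^1$.*

We write the inverse of this map as $Q_R(s)$, a polynomial parametrization of degree $d$.

*Proof.* Put $F(R;s,u)=\mathrm{Ch}(R,e_0+se_1,u)$. Its coefficients are sections of $d^2H$ on $\tilde S$. We first take $R=P$ and write $F(s,u)$, so that $h(F)\le d^2n$.

The coordinates of $P\wedge dP$ are sections of $\omega_X(2)$. Hence $h(\tau)\le w$ and $h(F(\tau,\cdot))\le dw$. By Lemma 4, $F(\tau,u)$ is proportional to $\prod_{i=1}^d(u\cdot A_i)$ with $A_1=\sigma P$. By (6),
$$\sum_{i\ge2}h(A_i)\le dw-qn\le2d^2q. \tag{8}$$

Let $M\in\overline K[s,u]$ be an irreducible factor of $F$ such that $u\cdot A_1$ divides $M(\tau,u)$. Put $\delta=\deg_sM$ and $a=\deg_uM$. Then
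$$qn\le h(M(\tau,\cdot))\le d^2n+\delta\,h(\tau). \tag{9}$$

*Step 1: $\delta=d$.* Otherwise (6) and (9) give
$$qn\le d^2n+(1-1/d)(qn+2d^2q).$$
This implies $q\le3d^3$, contradicting (5).

*Step 2: $a=1$.* Suppose $a\ge2$. By (8), $M(\tau,u)$ has a factor $u\cdot A_i$ with $h(A_i)\le2d^2q/(a-1)$. Parametrize the hyperplane $u\cdot A_i=0$ by a matrix whose entries are $0$ or, up to sign, coordinates of $A_i$. Restrict $M$ to this hyperplane.

The resulting polynomial $M^*$ is nonzero because $M$ is irreducible, and it is divisible by $s-\tau$. Therefore
$$h(\tau)\le h(M^*)\le h(M)+a\,h(A_i)\le5d^2n .$$
Now (9) gives $q\le d^2+5d^3$, again contradicting (5).

We have shown that for $R=P$,
$$F(R;s,u)=B(u)\,\big(u\cdot Q(s)\big), \tag{10}$$
where the entries of $Q(s)$, viewed as binary forms of degree $d$, have no common zero.

*Step 3: extension to $S$.* Let $U$ be the set of smooth points $R$ at which $R,e_0,e_1$ are independent and $F(R;s,\cdot)\ne0$ for all $s\in\mathbb P^1$. It is open and contains the generic point of $X$.

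Given $s_1,s_2\in k$ and $u_0,u_1\in k^{r+1}$, put $\phi_i(z)=F(R;s_i,u_0+zu_1)$. The $4\times4$ minors of the coefficient matrix of $\phi_1,z\phi_1,\phi_2,z\phi_2$ are sections of $4d^2H$. By (10) they vanish on $\tilde X$. Since $H\cdot\tilde X=n>4d^3$, they vanish identically on $\tilde S$.

For $R\in U$, write $F(R;s,u)=B(u)M(s,u)$, where $M$ has no nonconstant factor independent of $s$. For general $s_i$ and $u_i$, the two polynomials $M(s_i,u_0+zu_1)$ are coprime of degree $\deg_uM$. The vanishing of the minors gives a nontrivial relation between them with coefficients of degree at most $1$. So $\deg_uM\le1$. By the definition of $U$, we obtain (10) at $R$, with $Q(s)$ having no zero.

Each component of $C_R$, counted with multiplicity, contributes to $F(R;s,u)$ a factor of positive degree as a binary form in $s$. In (10) only one irreducible factor involves $s$. This proves assertion 2. Also $Q(s)$ is nonconstant and lies in $C_R\cap(e_0+se_1)^\perp$, and $C_R\not\subset e_1^\perp$. This proves assertion 3. ∎

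**Lemma 6.** *For all but finitely many $P\in X(k)$, the curve $C_P$ is smooth at $\sigma^{-1}P$.*

*Proof.* It suffices to treat the generic point $P$. Near $\sigma^{-1}P$ the surface $S'$ is smooth, so $C_P$ is reduced there. A general projection defined over $k$ maps $C_P$ birationally onto a geometrically integral plane curve of degree $d$ over $K$. The singular points of this plane curve have degree at most $d(d-1)<q$ over $K$.

On the other hand, an affine coordinate of the image of $\sigma^{-1}P$ is the $q$-th root of a separating element of $K$, so it has degree $q$. Hence the image is a smooth point, and so is $\sigma^{-1}P$. ∎

Choose a cofinite, $\sigma^2$-stable set $X^\circ\subset X\cap U$ of non-$\mathbb F_{q^2}$-rational points satisfying Lemma 6. Call $R\in S$ *good* if $R\in U$ and $R^\perp$ meets $X'$ in $n$ distinct points, all in $\sigma X^\circ$. The good points of $S'$ are the images of these under $\sigma$. A good point of $S$ does not lie on $X$.

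A general point of $S$ is good. Indeed, by the counterpart of Lemma 4, for almost all $Q\in X'$ only finitely many $R\in S$ have $R^\perp$ tangent to $X'$ at $Q$. Each of the finitely many exceptional $Q$ excludes only the curve $C_Q$.

We record two further facts, which also have symmetric counterparts.

**(T)** If $Q\in S'$ is good and $P\in X\cap C_Q$, then $C_Q$ and $C_{\sigma P}$ are smooth at $P$ and transversal to each other. This is because the first is transversal to $X$, while the second is smooth and tangent to $X$.

**(G)** Given a dense open $W\subset S'$, for general $R\in S$ almost all points of $C_R$ lie in $W$. This is because $C_R$ is irreducible and, $S$ being nondegenerate, no fixed curve lies in $R^\perp$ for general $R$.

## 5. The divisor cut by $X$ on $C_Q$

**Lemma 7.** *Let $R\in S$ be general and write $Q(s)=Q_R(s)$. Change the basis $e_0,e_1$, if necessary, so that $C_R\cap X'=\{Q(s_1),\dots,Q(s_n)\}$ with all $s_i$ finite. Then there are an integer $1\le\nu\le d$ and polynomials*
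$$P(s,t)=Rt^d+\sum_{j=1}^dR_j(s)t^{d-j},\qquad \Phi(s,t)=t^n+\sum_{j=1}^nc_j(s)t^{n-j},$$
*with $R_j$ vector-valued and $\deg R_j,\deg c_j\le j\nu$, having the following property. Whenever $s\in k$ and either $Q(s)$ is good or $s=s_i$, the map $t\mapsto P(s,t)$ is the normalization of $C_{Q(s)}$, and $\Phi(s,\cdot)$ defines the pullback of $X$.*

*Proof.* Let $\Sigma_0=\{(P,s)\in S\times\mathbb P^1:P\cdot Q(s)=0\}$. Its fibres over $\mathbb P^1$ are the curves $C_{Q(s)}$. By Proposition 5 and (G), $\Sigma_0$ is irreducible and generically reduced. Its generic fibre is birational to $\mathbb P^1$ over $k(s)$, since the map in Proposition 5(3) depends rationally on the point.

Let $\Sigma$ be the minimal resolution of the normalization of $\Sigma_0$, with projection $\pi:\Sigma\to S$. If $Q(s)\in\sigma U$, the fibre of the normalization over $s$ is irreducible, generically reduced and Cohen–Macaulay, of arithmetic genus $0$. It is therefore a smooth rational curve, and the resolution does not change it.

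The strict transform $E$ of $\{R\}\times\mathbb P^1$ is a section. It is contracted by $\pi$, so $\nu:=-E^2\ge1$. Over the smooth locus of $S$, the surface $\Sigma_0$ is a divisor in a smooth threefold, and its canonical class has degree $d-2$ on $\{R\}\times\mathbb P^1$. It is smooth at the general point of this curve, because $e_1\cdot Q(s)\not\equiv0$. So (2) gives $K_\Sigma\cdot E\le d-2$, that is, $\nu\le d$.

Every singular fibre of a ruled surface contains a $(-1)$-curve disjoint from a given section. Contracting such curves, we reach the Hirzebruch surface $\mathbf F_\nu$. This changes neither a neighbourhood of $E$ nor the smooth fibres. Take standard coordinates $(s,t)$ on $\mathbf F_\nu$ with $E=\{t=\infty\}$. The line bundle of degree $m$ on the fibres and degree $0$ on $E$ has as its sections the polynomials $\sum_j f_j(s)t^{m-j}$ with $\deg f_j\le j\nu$.

The map $\pi$ is regular along $E$, sends $E$ to $R$, and has degree $d$ on the general fibre. This gives $P(s,t)$. The closure of the pullback of $X$ to the generic fibre has degree $n$ on the fibres. It misses $E$, since $R\notin X$. This gives $\Phi$.

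For the stated values of $s$, the curve $C_{Q(s)}$ meets $X$ in finitely many smooth points of $S$. So near that fibre $\pi^*X$ is a Cartier divisor without vertical component, and it is defined by $\Phi$. ∎

By (1) and Lemma 6, there are $\alpha_i,\alpha_i'\in k$ with
$$\Phi(s_i,t)=(t-\alpha_i)^q(t-\alpha_i'),\qquad P(s_i,\alpha_i)=\sigma^{-1}Q(s_i)\ \text{ in }\mathbb P^r. \tag{11}$$
Thus $c_j$ has $n$ distinct zeros for $2\le j\le q-1$. Since $\deg c_j\le jd$,
$$c_2=\dots=c_J=0,\qquad\text{where } J=\lfloor q/d\rfloor. \tag{12}$$
Note that $2\le J\le q-1$.

**Proposition 8.** *Let $Q\in S'$ be general. Let $P(z)$ be any degree $d$ parametrization of the normalization of $C_Q$ with $P(\infty)\notin X$. Then the pullback of $X$ is defined by a polynomial*
$$\varphi(z)=z^{q+1}+b_1z^q+b_qz+b_{q+1}.$$
*Moreover, $N(z,v)=P(z)\cdot P^\sigma(v)$ vanishes on the curve $zv+b_1v+b_qz+b_{q+1}=0$.*

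*Proof.* Since $Q$ is good, the pullback is defined by a monic squarefree polynomial $\varphi$ of degree $n$.

For general $a\in k$, Lemma 7 applies to $R=P(a)$, by (G). We have $Q\in C_R$, and we may assume that $Q$ corresponds to a finite value of $s$. The coordinate $t$ on that fibre is an affine function of $1/(z-a)$. Condition (12) says that $\Phi(s,\cdot)$ lies in the span of $t^{q+1}$, $t^q$ and the polynomials of degree at most $q-J$. This span is stable under affine substitutions. In terms of Hasse derivatives,
$$t^n\varphi(a+1/t)=\sum_j\varphi^{(j)}(a)\,t^{n-j}.$$
As $a$ is general, it follows that $\varphi^{(j)}=0$ for $2\le j\le J$.

Let $q'$ be the least power of $p$ exceeding $J$; it divides $q$. Apply Lucas's theorem with $j=2$ and with the powers $j$ of $p$ in $[2,J]$. It shows that all exponents in $\varphi$ are $0$ or $1$ modulo $q'$. Now enlarge $q'$ to the largest divisor of $q$ with this property, and put $\varepsilon=q/q'<d$. Then
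$$\varphi(z)=zA(z^{q'})+B(z^{q'}),\qquad \deg A=\varepsilon,\quad\deg B\le\varepsilon .$$
The polynomials $A$ and $B$ are coprime, because $\varphi$ is squarefree. Put $\psi=-B/A$.

If $z_0$ is a root of $\varphi$ and $y_0=z_0^{q'}$, then $(\psi(y_0),y_0^\varepsilon)=(z_0,z_0^q)$. Also $N(z_0,z_0^q)=0$, because $P(z_0)\in X$. So the polynomial $A(y)^dN(\psi(y),y^\varepsilon)$ has $n$ distinct zeros. Its degree is at most $2d\varepsilon<n$, and hence
$$N(\psi(y),y^\varepsilon)=0. \tag{13}$$

Suppose $\varepsilon>1$, so that $p\mid\varepsilon$. Differentiating (13) gives $(\partial_zN)(\psi(y),y^\varepsilon)\,\psi'(y)=0$. By (T),
$$(\partial_zN)(z_0,z_0^q)=P'(z_0)\cdot\sigma(P(z_0))\ne0$$
at every root $z_0$. So $\psi'$ has $n>2\varepsilon$ zeros and vanishes identically. Then $A,B\in k[y^p]$, contradicting the maximality of $q'$.

Thus $\varepsilon=1$, which is the first assertion. The second is (13). ∎

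## 6. The covering plane

Fix a general $R\in S$ and use the notation of Lemma 7. By (G), Proposition 8 applies to $Q(s)$ for almost all $s$. Hence $\Phi=t^{q+1}+c_1t^q+c_qt+c_{q+1}$. Put $\Delta=c_{q+1}-c_1c_q$, which is nonzero since $\Phi(s,\cdot)$ is squarefree for general $s$. With $V(v)=P^\sigma(s^q,v)$, the second assertion of Proposition 8 becomes
$$P(s,t)\cdot V\Big(-c_q-\frac{\Delta}{t+c_1}\Big)=0\qquad\text{in }k(s,t). \tag{14}$$
The main point of the next proof is that $s^q$ can be replaced in (14) by an independent variable.

**Proposition 9.** *There is a finite separable morphism $f:\mathbb P^2\to S$ of degree $d$, with $f^*\mathcal O(1)=\mathcal O(d)$, that maps a general line birationally onto $C_Q$ for a general $Q\in S'$.*

*Proof.* Expand (14) at $t=\infty$. The first two terms give
$$R\cdot V(-c_q)=0,\qquad R_1\cdot V(-c_q)=\Delta\,\big(R\cdot V'(-c_q)\big). \tag{15}$$

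At $s=s_i$, the map $V$ parametrizes $C_{\sigma Q(s_i)}$, and (11) gives $V(-c_q)=V(\alpha_i^q)=Q(s_i)$. By the counterpart of (T), $R^\perp$ is transversal to this curve at $Q(s_i)$. Hence $R\cdot V'(-c_q)\ne0$.

So $-c_q$ is a simple root of the polynomial $R\cdot V(v)\in k(s^q)[v]$. It is therefore both separable and purely inseparable over $k(s^q)$. Thus $c_q=c(s^q)$ for some rational function $c$.

The vector $R_1(s)$ is tangent to $S$ at $R$ and orthogonal to $Q(s)$. Hence
$$R_1\equiv\beta(s)(e_0+se_1)\pmod R,$$
where $\beta$ and $s\beta$ are polynomials of degree at most $\nu$. Now (15) shows that
$$\Delta=\beta(s)\big(A(s^q)+sB(s^q)\big)$$
for some rational functions $A,B$. Since $\Delta\neq0$, we have $\beta\ne0$ and $(A,B)\ne(0,0)$.

Let $s'$ be a new variable, and consider
$$(t+c_1(s))^d\;P(s,t)\cdot P^\sigma\Big(s',\,-c(s')-\frac{\beta(s)\,(A(s')+sB(s'))}{t+c_1(s)}\Big)\ \in\ k(s')[s,t].$$
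Its degree in $s$ is at most $2d\nu\le 2d^2<q$. By (14), it vanishes when $s'=s^q$. Since $1,s,\dots,s^{q-1}$ are linearly independent over $k(s^q)$, it vanishes identically.

Put $T=(t+c_1(s))/\beta(s)$. Regard $(s,T)$ as affine coordinates on $\mathbb P^2$, and let $f:\mathbb P^2\dashrightarrow S$ be given by $P(s,t)$. The identity just proved says that, for general $(s',v)$, the map $f$ sends the line
$$A(s')+B(s')\,s+(v+c(s'))\,T=0 \tag{16}$$
into $C_Q$, where $Q=P^\sigma(s',v)$.

The lines (16) cover a dense subset of the plane, so a general one maps onto $C_Q$. The point $Q$ is general in $S'$. It is also determined by $C_Q$, since the ratio of two linear forms cutting the same divisor on $S$ is constant. So the lines (16) form a two-dimensional family, and they include the general line.

The extension $k(s,T)/k(S)$ is generated by a root $s$ of $P\cdot Q(s)$, where now $P$ is the generic point of $S$. This polynomial is irreducible of degree $d$, because $\Sigma_0$ is irreducible and generically reduced. It is separable, because $dQ/ds\ne0$ and $S$ is nondegenerate. So $f$ is separable of degree $d$.

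In the étale locus of $f$, the pairs of distinct points with the same image form a set of dimension at most $2$. A general line therefore contains only finitely many such pairs, and $f$ is birational on it. As $\deg C_Q=d$, the map $f$ is given by forms of degree $d$.

Two general members of this linear system meet in $\deg f\cdot\deg S=d^2$ points outside the base locus. By Bézout's theorem, the base locus is empty. Thus $f$ is a morphism, and it is finite since $f^*\mathcal O(1)$ is ample. ∎

**Lemma 10.** *The cover $f$ is Galois, with group $G\subset\mathrm{PGL}_3(k)$.*

*Proof.* Let $I=\{(x,Q)\in\mathbb P^2\times S':f(x)\cdot Q=0\}$. It has pure dimension $3$. Its fibres over $\mathbb P^2$ are the curves $C_{f(x)}$, and the general one is irreducible. So $I$ is irreducible. The pairs $(x,Q)$ for which $x$ lies on a line contained in $f^{-1}(C_Q)$ form a closed subset of $I$, of dimension $3$ by Proposition 9. Hence every $f^{-1}(C_Q)$ is a union of lines.

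Let $Z$ be the normalization of a component of $\mathbb P^2\times_S\mathbb P^2$ dominating $S$. Its two projections $p_1,p_2$ are finite and separable. For a general line $\ell$, the divisor $p_1^*\ell$ is reduced, and it is irreducible by Bertini's theorem. Its image under $p_2$ lies in $f^{-1}(f(\ell))$, so it is a line $\ell'$.

The divisor $p_2^*\ell'-p_1^*\ell$ is effective. It is numerically trivial, because $p_1^*\mathcal O(d)\cong p_2^*\mathcal O(d)$. Hence it is zero. So $p_1$ and $p_2$ are defined by the same net, and $p_2=\gamma p_1$ for some $\gamma\in\mathrm{PGL}_3(k)$. Every dominant component of the fibre product is thus the graph of a projective transformation, as required. ∎

**Proof of the Theorem.** Let $Y$ be the reduced union of the curves contained in $f^{-1}(X)$, with equation $\Psi$. Each component of $Y$ dominates $X$.

On a general line, $f$ is the normalization of a general $C_Q$. So $\deg\Psi=n$. By Proposition 8, the polynomial $\Psi(x+zy)$ contains no power $z^j$ with $2\le j\le q-1$, for general and hence for all $x,y\in k^3$. Taking $y$ to be a coordinate vector, we see that no variable occurs in $\Psi$ with an exponent between $2$ and $q-1$. Since $\deg \Psi=q+1>3$,
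$$\Psi=\sum_{i,j}a_{ij}x_ix_j^q .$$

If $(a_{ij})$ were singular, then after a linear change of coordinates $\Psi$ would have degree at most $1$ in one variable. All components of $Y$ would be rational, which is impossible as $g>0$. So $(a_{ij})$ is invertible. By Lang's theorem, we can choose coordinates in which $Y=\mathcal H_q$.

The group $G$ has order $d$ and preserves $Y$, so $G\le\mathrm{PGU}(3,q)$. Comparing the degrees of $f^*\mathcal O(1)|_Y$ and $\mathcal O_X(1)$ shows that $Y\to X$ has degree $d$. We obtain an isomorphism $\iota:\mathcal H_q/G\to X$ over $k$.

Both curves are $\mathbb F_{q^2}$-maximal, so Frobenius acts on both Jacobians as multiplication by $-q$ [FGT, Lemma 1.1]. Hence $\iota$ and its Frobenius conjugate induce the same isomorphism of Jacobians. Since $g\ge2$, the automorphism group of $X$ acts faithfully on its Jacobian. So $\iota$ equals its conjugate and is defined over $\mathbb F_{q^2}$. ∎

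## 7. Proofs of the corollaries

Let $g>q^{5/3}$, and write $X=\mathcal H_q/G$ with $|G|=m$. The Hurwitz formula reads
$$q^2-q-2=m(2g-2)+\sum_{\gamma\ne1}i(\gamma). \tag{17}$$
The contributions to the different satisfy $0\le i(\gamma)\le q+2$, and $i(\gamma)\ge q+1$ when $\gamma$ is an involution [MZ].

**Proof of Corollary 1.** Formula (17) gives $m\le(q+2)/2$, and then $q^2/m-q\le2g\le q^2/m$. So every nonzero limit of $g/q^2$ has the form $1/(2m)$.

Conversely, there are infinitely many primes $q\equiv-1\pmod m$. For each, the maximal curve $y^q+y=x^{(q+1)/m}$ has genus $\frac{q-1}2\big(\frac{q+1}m-1\big)$, so $1/(2m)$ is a limit. Curves of genus $0$ give the limit $0$. ∎

**Proof of Corollary 2.** For $q\ge223$ we have $g_3\ge q(q-1)/6>q^{5/3}$ and $g_3>\lambda_q$. For $q\ge521$ we have $\lambda_q\ge q(q-2)/8>q^{5/3}$. So the Theorem applies to all curves in the statement, and all of them have $g>\lambda_q$.

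If $m\ge5$, then $g\le q^2/10<\lambda_q$. If $m=4$, then $G$ contains an involution, and (17) gives $g\le\lambda_q$. So $m\le3$. The cases $m=1,2$ give the unique curves of genus $g_1$ and $g_2$.

The quotients of $\mathcal H_q$ of prime degree are classified up to isomorphism in [CKT, Theorem 2.1]. For $m=3$ there is one conjugacy class of subgroups for each of the following values of $i(\gamma)$:

* $i(\gamma)=2$ or $q+2$, if $q\equiv0\pmod3$;
* $i(\gamma)=2$, if $q\equiv1\pmod3$;
* $i(\gamma)=0$, $3$ or $q+1$, if $q\equiv2\pmod3$.

Substituting these values in (17) gives the table, with one curve for each genus. ∎
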